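\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\A{{\mathbb A}}
\renewcommand\P{{\mathbb P}}
\newcommand\cO{{\mathcal O}}
\newcommand\cA{{\mathcal A}}
\newcommand\cG{{\mathcal G}}
\newcommand\fl{{\mathfrak l}}
\newcommand\ord{\operatorname{ord}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Integral points on elliptic curves over function fields]{UNIFORM BOUNDS FOR INTEGRAL POINTS ON ELLIPTIC CURVES OVER COMPLEX FUNCTION FIELDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count integral points on elliptic curves over the function field of a complex curve. Hindry and Silverman (1988) gave a bound which is exponential in the Mordell--Weil rank. We remove the dependence on the rank: a minimal nonconstant equation $y^2=x^3+A(t)x+B(t)$ has at most $N$ solutions in $\C[t]$, for an absolute constant $N$. For $S$-integral points over a curve of genus $q$, the bound depends only on $q$ and $|S|$. More generally, the number of rational points whose canonical height is at most $\lambda$ times the height of the elliptic curve is bounded in terms of $q$ and $\lambda$.
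\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be the function field of a smooth projective curve $C$ of genus $q$ over $\C$, and let $E$ be an elliptic curve over $K$. We identify the points of $E(K)$ with the sections of the relatively minimal elliptic surface $X\to C$, and write $O$ for the zero section. The {\bf height} of $E$ is the integer $\chi=\chi(\cO_X)$; the minimal discriminant has degree $12\chi$. We always assume that $\chi\geq1$, that is, $E$ has a place of bad reduction. Over $\C(t)$ this excludes only the constant curves.

Let $S\subset C$ be finite. A point $P\neq O$ is {\bf $S$-integral} if it meets $O$ only above $S$. For a Weierstrass equation which is minimal outside $S$, this says that the coordinates of $P$ have no poles outside $S$. Hindry and Silverman \cite{HS} bounded the number of $S$-integral points in terms of $q$, $|S|$ and the rank of $E(K)$. Their bound is exponential in the rank, and it is not known whether ranks are bounded, even over $\C(t)$; see \cite{Ul}. The uniformity problem, studied over number fields by Abramovich \cite{Ab}, asks for a bound which does not depend on $E$ at all. We solve it over complex function fields.

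\begin{theorem}\label{integral}
For all $q,s\geq0$ there is a number $N(q,s)$ with the following property. If $C$ has genus $q$ and $|S|\leq s$, then every elliptic curve over $K$ with $\chi\geq1$ has at most $N(q,s)$ $S$-integral points.
\end{theorem}

\noindent The curve need not be semistable, and its $j$-invariant may be constant. For $C=\P^1$ and $S=\{\infty\}$ we get the following.

\begin{cor}\label{poly}
There is an absolute constant $N$ with the following property. Let $A,B\in\C[t]$ be not both constant, with $4A^3+27B^2\neq0$, and suppose that no nonconstant polynomial $f$ satisfies $f^4\mid A$ and $f^6\mid B$. Then $y^2=x^3+Ax+B$ has at most $N$ solutions $(x,y)\in\C[t]^2$.
\end{cor}

Integrality is used only to bound the heights of the points. Our main result is about all points of small height. For an integer $\lambda\geq1$, put
$$\Sigma_\lambda(E)=\{P\in E(K): P\cdot O\leq\lambda\chi\}.$$

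\begin{theorem}\label{small}
The cardinality of $\Sigma_\lambda(E)$ is bounded in terms of $q$ and $\lambda$.
\end{theorem}

Shioda's formula \cite{SS} for the canonical height $\hat h(P)=\frac12\langle P,P\rangle$ gives $|\hat h(P)-P\cdot O|\leq\chi$. So Theorem \ref{small} also bounds the number of points with $\hat h(P)\leq\lambda\chi$. In particular, among any $n$ independent points there is one with $\hat h(P)\geq\psi_q(n)\chi$, where $\psi_q(n)$ is independent of $E$ and tends to infinity with $n$.

\medskip
Theorem \ref{small} splits into two statements. The first says that the points of small height satisfy a common differential equation. Write $x',x'',\dots$ for derivatives with respect to a nonconstant $t\in K$. The choice of $t$ is immaterial, since changing it transforms these derivatives $K$-linearly.

\begin{theorem}\label{ode}
For every $\lambda$ there are $k_0,d_0\geq1$ such that the following holds when $\chi$ is large in terms of $q$ and $\lambda$. There is a nonzero polynomial $R$ over $K$, of degree at most $d_0$, such that
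\begin{equation}\label{R}
R(x,x',\dots,x^{(k_0)})=0
\end{equation}
for all $(x,y)\in\Sigma_\lambda(E)$ with $y\neq0$.
\end{theorem}

The second, which takes most of the work, says that such an equation has few solutions of small height.

\begin{theorem}\label{few}
Let $R$ be any nonzero polynomial over $K$ in $k_0+1$ variables, of degree at most $d_0$. The number of points of $\Sigma_\lambda(E)$ satisfying \eqref{R} is bounded in terms of $q$, $\lambda$, $k_0$ and $d_0$.
\end{theorem}

To prove Theorem \ref{few}, we pass an auxiliary surface through the jets of many solutions. The form $\theta=(dx-x'dt)/y$ vanishes along each of them. We control the poles of $\theta$ by Hankel determinants of the derivatives of $x$ and $y$, which have unusually small height. With too many solutions, $\theta$ then contradicts Bogomolov's vanishing theorem. The argument uses compactness twice, and we obtain no explicit value for the constants.

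\medskip
\noindent{\bf Background and earlier results.} Over number fields, Lang \cite{La} conjectured that the number of integral points on a quasi-minimal model is at most exponential in the rank. Hindry and Silverman \cite{HS} derived such a bound from Szpiro's conjecture, and treated function fields unconditionally. Following the work of Caporaso, Harris and Mazur \cite{CHM} on rational points, Abramovich \cite{Ab} and Pacelli \cite{Pa} showed that the Lang--Vojta conjecture gives a bound independent of the rank for stably integral points. Theorem \ref{integral} is an unconditional function field version of this statement, for all integral points. In positive characteristic there is no uniform bound \cite{Co}.

Recent work on integral sections and on surfaces, such as \cite{Do} and \cite{En}, deals with a fixed family or a fixed surface. Here the surfaces $X$ have unbounded Chern numbers, and the problem is to make every estimate uniform in $X$.

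Several of our tools are classical. Theorem \ref{ode} comes from the Riemann--Roch computation of Green and Griffiths \cite{GG}; see also \cite{Dem}. The relation between Hankel determinants and meromorphic continuation is due to Hadamard \cite{Ha}, and Step 2 in the proof of Theorem \ref{schwarz} is a non-archimedean version of a lemma of Gonchar \cite{Go}. Lemma \ref{bog} is Bogomolov's \cite{Bo}. The height bound in Section \ref{sec5} is the standard argument of Siegel and Mason; see \cite{Ma} and \cite{HS}. For basic facts on elliptic surfaces we refer to \cite{SS}.

\medskip
\noindent{\bf Outline.} Section \ref{sec2} treats bounded $\chi$ and proves Theorem \ref{ode}. Section \ref{sec3} bounds the poles of $\theta$. In Section \ref{sec4} we construct the auxiliary surface and prove Theorems \ref{few} and \ref{small}. Integral points are discussed in Section \ref{sec5}.

\section{A differential equation for points of small height}\label{sec2}

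In this section we work on the surface $X$. Let $F$ be a fibre. Recall that
$$K_X\equiv\kappa F\quad\text{with }\kappa=\chi+2q-2,\qquad c_2(X)=12\chi,$$
that $b_2(X)=12\chi+4q-2$, and that every section has self-intersection $-\chi$.

\begin{lemma}\label{bounded}
The cardinality of $\Sigma_\lambda(E)$ is bounded in terms of $q$, $\lambda$ and $\chi$.
\end{lemma}

\proof The class $v_P=P-O-(P\cdot O+\chi)F$ lies in the orthogonal complement of $O$ and $F$ in $\mathrm{NS}(X)_{\mathbb R}$. This space is negative definite, of dimension less than $12\chi+4q$. For distinct $P,Q\in\Sigma_\lambda(E)$ we have
$$-v_P^2=2\chi+2P\cdot O\leq2(\lambda+1)\chi,\qquad -(v_P-v_Q)^2=2\chi+2P\cdot Q\geq2.$$
So the $v_P$ are separated points in a ball of bounded radius and dimension. \qed

\medskip
{\bf Proof of Theorem \ref{ode}.} Fix an integer $k=k_0$ with $\log k\geq4\lambda+32$. Let $b$ be a large integer and $m=kb$. Let $\mathcal J$ be the Green--Griffiths bundle of jet differentials of order $k$ and weight $m$ on $X$. It has a filtration with graded pieces
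$$W_a=S^{a_1}\Omega_X\otimes\cdots\otimes S^{a_k}\Omega_X,\qquad a_1+2a_2+\cdots+ka_k=m.$$
Let $G=\cO_X(bO-b(\lambda+1)\chi F)$. By Riemann--Roch, the Euler characteristic of $W_a\otimes G$, divided by its rank, equals
\begin{equation}\label{RR}
\frac{b\kappa}{2}\Big(\sum a_j-1\Big)-\Big(\lambda+\frac32\Big)b^2\chi+\chi-2\chi\sum a_j(a_j+2).
\end{equation}

Give the index $a$ a probability proportional to the rank $\prod(a_j+1)$. As $b\to\infty$, the distribution of $(ja_j/m)_j$ tends to the measure on the simplex $\sum s_j=1$ with density proportional to $\prod s_j$. For this measure, $s_j$ has mean $1/k$ and $s_j^2$ has mean $3/(k(2k+1))$. So we can fix $b$, depending only on $k$, such that $\sum a_j-1$ has mean at least $b\log k$ and $\sum a_j(a_j+2)$ has mean at most $3b^2$. If $\chi\geq4$, then $\kappa\geq\chi/2$, and the mean of \eqref{RR} is at least
$$b^2\chi\Big(\frac14\log k-\lambda-\frac{15}{2}\Big)>0.$$
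Thus $\mathcal J\otimes G$ has positive Euler characteristic.

On a smooth fibre, $\Omega_X$ is an extension of trivial line bundles. Hence the restriction of $(\mathcal J\otimes G)^*\otimes K_X$ is a successive extension of line bundles of degree $-b$, and has no sections. By Serre duality $H^2(\mathcal J\otimes G)=0$, and so $H^0(\mathcal J\otimes G)\neq0$.

The $k$-jets of reparametrizations tangent to the identity form a unipotent group acting on this space. Let $Q\neq0$ be a fixed vector. For $P\in\Sigma_\lambda(E)$, evaluating $Q$ on the jets of $P$ gives a section of $K_C^{\otimes m}\otimes P^*G$. The degree of this line bundle is at most $b(k(2q-2)-\chi)$. So the section is zero when $\chi>2kq$.

Since $Q$ is invariant, it does not vanish identically on the jets parametrized by $t$. On these it is a nonzero polynomial in $x',\dots,x^{(k)}$ of degree at most $m$, with coefficients in $K(E)$. The coefficients have poles only on $E[2]$, of order at most $2m$. To see this, use the local coordinate $y$ at a point of order two, where $y^{(j)}$ has denominator $y^{2j-1}$, and the coordinate $x/y$ at $O$. Multiplying by $y^{2m}$ and taking the norm from $K(E)$ to $K(x)$ gives a nonzero polynomial $R$, of degree bounded in terms of $m$. \qed

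\section{A Schwarz lemma for jets}\label{sec3}

In this section we bound the form $\theta$ in terms of functions which have small height on $\Sigma_\lambda(E)$. A {\bf valued field} will mean a field of characteristic zero with a non-archimedean absolute value which is trivial on $\Q$. For $f=\sum f_j\tau^j$ we write $|f|_r=\sup_j|f_j|r^j$.

\subsection{The invariant differential and Hankel determinants}

\begin{lemma}\label{inv}
Let $\delta$ be a derivation of a valued field with $|\delta f|\leq c|f|$ for all $f$, where $c>0$. Suppose that $y^2=x^3+ax+b$, with $y\neq0$ and $\delta a=\delta b=0$. Then
$$|\delta x/y|\cdot\max(|a|^{1/4},|b|^{1/6})\leq c.$$
\end{lemma}

\proof Put $v=3x^2+a$ and $d=|\delta x|/c$. Applying the hypothesis to $x$, $v$ and $y^2$ gives
$$d\leq|x|,\qquad d|x|\leq|v|,\qquad d|v|\leq|y|^2.$$
Hence $d^2|x|\leq|y|^2$, $d^3\leq|y|^2$ and $d^4|v|\leq|y|^4$. In other words $d\mu\leq|y|$, where $\mu=\max(|x|^{1/2},|v|^{1/4},|y|^{1/3})$. Finally $a=v-3x^2$ and $b=y^2-x^3-ax$, so $|a|\leq\mu^4$ and $|b|\leq\mu^6$. \qed

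\medskip
Fix an integer $M\geq2$ and put $p=M^2$. For $n\geq p$, an {\bf $n$-minor} of $f=\sum f_j\tau^j$ is a determinant
$$\det(f_{j_\alpha+\beta})_{0\leq\alpha,\beta\leq p},\qquad n\leq j_0<\cdots<j_p\leq Mn.$$
When $f$ is only given modulo $\tau^{k+1}$, we consider only those $n$ with $Mn+p\leq k$.

\begin{theorem}\label{schwarz}
There is $k\geq1$, depending only on $M$, with the following property. Let $\mathbb F$ be a valued field, let $w$ be a derivation with $|wf|\leq|f|$ for all $f\in\mathbb F$, and let $u\in\mathbb F$. Let $a,b\in\mathbb F[[\tau]]$ be killed by $\delta=w-u\,d/d\tau$, where $w$ acts on coefficients. Let $x,y\in\mathbb F[[\tau]]$ satisfy
$$y^2\equiv x^3+ax+b\pmod{\tau^{k+1}}.$$
Let $\rho,\Lambda$ be positive real numbers with $\Lambda^{-1}\leq\rho\leq1$, and assume:
\begin{enumerate}
\item the number $\gamma=\max(|a|_\rho^{1/4},|b|_\rho^{1/6})$ is at most $\Lambda$, and it is attained at one of the coefficients $a_0,\dots,a_3,b_0,\dots,b_5$;
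\item $|u|\leq\rho^{-1}$, both $|y_0|$ and $|4a_0^3+27b_0^2|$ are at least $\Lambda^{-1}$, and $|x_j|,|y_j|\leq\Lambda^{j+1}$ for $j\leq k$;
\item the $n$-minors of $x$ and $y$ modulo $\tau^{k+1}$ have absolute value at most $\rho^{-(p+1)n}$.
\end{enumerate}
Then
\begin{equation}\label{schw}
\left|\frac{wx_0-ux_1}{y_0}\right|\leq\gamma^{-1}\rho^{-2}\Lambda^{3/M}.
\end{equation}
\end{theorem}

\proof {\it Step 1: passing to a limit.} Note that $\gamma\geq\Lambda^{-1/12}$ by (2). If $\Lambda=1$, then $\rho=\gamma=1$ and \eqref{schw} follows from (2). Suppose that there is a counterexample for every $k$. After raising each absolute value to a power, we may assume that $\Lambda=2$ in all of them.

Take the ring of bounded sequences of elements of these fields, modulo the sequences which tend to $0$ along a nonprincipal ultrafilter. This is a complete valued field, which we again call $\mathbb F$. The derivations $w$, the elements $u,a_j,b_j,x_j,y_j$ and the numbers $\rho,\gamma$ all pass to the limit. We obtain an exact solution of $y^2=x^3+ax+b$ in $\mathbb F[[\tau]]$, satisfying (1)--(3) for all $j$ and all $n\geq p$. The series $\eta=\delta x/y$ has constant term $\eta_0=(wx_0-ux_1)/y_0$, and
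\begin{equation}\label{bad}
|\eta_0|\geq\gamma^{-1}\rho^{-2}2^{3/M}.
\end{equation}

Fix $0<r<2^{-1/M}\rho$. Let $\cA$ be the ring of series with $|f_j|r^j\to0$. It is complete for the multiplicative norm $|\cdot|_r$, it contains $a$ and $b$, and it is stable under $\delta$. By Weierstrass preparation, each nonzero $f\in\cA$ is a unit times a polynomial, whose degree is the largest $j$ with $|f_j|r^j=|f|_r$. In particular $\cA$ is a principal ideal domain.

\medskip
{\it Step 2: $x$ and $y$ lie in the fraction field of $\cA$.} We treat $x$. Let $n\geq p$. Consider the linear map which sends a polynomial $Q$ of degree at most $p$ to the part of $Qx$ in degrees $n+p,\dots,Mn+p$. Give both spaces the norm $|\cdot|_\rho$. The matrix of this map is $(x_{j+\beta})$, and the weighted size of an entry is $|x_{j+\beta}|\rho^{j+\beta}$. By (3), all maximal minors have weighted size at most $1$.

Perform column elimination, always with a pivot of largest weighted size. The column operations are isometries, the sizes of the pivots do not increase, and their product is at most $1$. The last column therefore gives a polynomial $Q_n$ with $|Q_n|_\rho=1$ whose image has norm at most $1$. Let $P_n$ be the truncation of $Q_nx$ modulo $\tau^{Mn}$. Using (2) for the low coefficients, we get $|P_n|_\rho\leq2^{n+p}$.

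The polynomial $P_{n+1}Q_n-P_nQ_{n+1}$ is divisible by $\tau^{Mn}$, and we have $(r/\rho)^p\leq|Q_n|_r\leq1$. Hence
$$\left|\frac{P_{n+1}}{Q_{n+1}}-\frac{P_n}{Q_n}\right|_r\leq2^{n+p+1}(r/\rho)^{Mn-2p}\longrightarrow0.$$
So $P_n/Q_n$ converges to an element $f$ of the completion $\mathcal H$ of the fraction field of $\cA$.

An injective linear map from a finite-dimensional normed space over $\mathbb F$ is bounded below. The map $Q\mapsto Qf$, from polynomials of degree at most $p$ to $\mathcal H/\cA$, sends $(Q_n)$ to a null sequence. So it is not injective: there is $Q\neq0$ with $P=Qf\in\cA$. Now $|Q_nP-QP_n|_r\to0$, and
$$Q_nP-QP_n\equiv Q_n(P-Qx)\pmod{\tau^{Mn}}.$$
If $P-Qx$ had finite order $j$ in $\tau$, multiplication by it modulo $\tau^{j+p+1}$ would be injective on polynomials of degree at most $p$. It would also send $(Q_n)$ to a null sequence, which is impossible. Thus $x=P/Q$.

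\medskip
{\it Step 3: $\eta$ lies in $\cA$.} Let $\varpi$ be a prime of $\cA$, with local ring $\cA_\varpi$. Put $\Delta=4a^3+27b^2$; it is nonzero by (2).

Suppose that $\varpi\nmid\Delta$. The equation defines an elliptic curve over the subring $\Q[a,b,\Delta^{-1}]$ of $\cA_\varpi$, and $dx/y$ is a regular relative differential on it. By properness, $(x,y)$ extends to an $\cA_\varpi$-point. Since $\delta$ kills the subring, $\eta$ is the contraction of $\delta$ with the pullback of $dx/y$. So $\eta\in\cA_\varpi$.

Suppose that $\varpi\mid\Delta$. From $\delta\Delta=0$ we get $\varpi\mid\delta\varpi$, so $\delta$ does not decrease $\ord_\varpi$. By Lemma \ref{inv} for the $\varpi$-adic absolute value,
$$\ord_\varpi\eta\geq-\min\big(\tfrac14\ord_\varpi a,\tfrac16\ord_\varpi b\big).$$
By (1) and Weierstrass preparation, $\ord_\varpi a\leq3$ or $\ord_\varpi b\leq5$. Hence $\ord_\varpi\eta>-1$, and again $\eta\in\cA_\varpi$.

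\medskip
{\it Step 4: the estimate.} We have $|\delta f|_r\leq(\rho r)^{-1}|f|_r$ on $\cA$, and hence on its fraction field. By (1), $\max(|a|_r^{1/4},|b|_r^{1/6})\geq\gamma r/\rho$. Step 3 and Lemma \ref{inv} give
$$|\eta_0|\leq|\eta|_r\leq\gamma^{-1}r^{-2}.$$
Letting $r$ tend to $2^{-1/M}\rho$, we contradict \eqref{bad}. \qed

\subsection{An embedding of the jet space}\label{setup}

The {\bf height} of a finite family of elements of $K$ is
$$h(f_1,\dots,f_\nu)=\sum_{c\in C}\max(0,-\ord_cf_1,\dots,-\ord_cf_\nu).$$
We write $z$ for a uniformizer at a point $c\in C$.

Take an equation $y^2=x^3+Ax+B$ for $E$, with $\Delta=4A^3+27B^2$. Let $\ell_c$ be the integer for which the equation with coefficients $z^{4\ell_c}A$, $z^{6\ell_c}B$ is minimal at $c$. The divisor $\fl=\sum\ell_c\,c$ has degree $\chi$, and rescaling the equation replaces it by any linearly equivalent divisor. Assume that $\chi\geq q$. Every divisor class of degree $q$ is effective, so we can choose $\fl$ effective and supported on at most $q+1$ points. Then $h(A)\leq4\chi$, $h(B)\leq6\chi$, $h(\Delta)\leq12\chi$, and
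\begin{equation}\label{hxy}
h(x)\leq2(\lambda+1)\chi,\quad h(y)\leq3(\lambda+1)\chi\qquad\text{for }(x,y)\in\Sigma_\lambda(E).
\end{equation}

Choose $t$ of degree at most $q+1$. Let $S_0$ consist of the support of $\fl$ and the zeros and poles of $dt$. Choose an integer $c_0\geq1$ with $|\ord_c(z\,dt/dz)|\leq c_0$ for all $c$, and a function $g\in K$ with a pole of order at least $c_0$ at each point of $S_0$. We can do this so that $|S_0|$, $c_0$ and $h(g)$ are bounded in terms of $q$. Note that $\ord_cf'\geq\ord_cf-c_0$ for all $f\in K$.

For $f\in K$ put $f[\tau]=\sum f^{(j)}\tau^j/j!$. The {\bf jet space} $J_k$ is the affine $K$-variety with coordinates $x_0,\dots,x_k,y_0,\dots,y_k,1/y_0$ defined by
$$\Big(\sum y_j\tau^j\Big)^2\equiv\Big(\sum x_j\tau^j\Big)^3+A[\tau]\sum x_j\tau^j+B[\tau]\pmod{\tau^{k+1}}.$$
A point $P=(x,y)\in E(K)$ with $y\neq0$ has a jet $j_kP\in J_k(K)$, given by $x[\tau]$ and $y[\tau]$.

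Suppose that an absolute value on a field containing $K$ is trivial on $\C$. We put $|\fl|=|z|^{\ell_c}$ if its restriction to $K$ corresponds to the point $c$, and $|\fl|=1$ if this restriction is trivial.

\begin{prop}\label{embed}
Given $\lambda$ and $\eps>0$, there are positive integers $k,e,\nu$ and a closed embedding $\Phi=(\phi_1,\dots,\phi_\nu):J_k\to\A^\nu_K$ as follows. The $\phi_i$ include the coordinates of $J_k$. They are polynomials over $\mathbb Z$, depending only on $\lambda$ and $\eps$, in these coordinates and in $g,A,B,1/\Delta$. Moreover:
\begin{itemize}
\item[(a)] If $\chi$ is large in terms of $q,\lambda,\eps$, then $h(\Phi(j_kP))\leq\eps e\chi$ for all $P\in\Sigma_\lambda(E)$ with $2P\neq O$.
\item[(b)] Let $\mathbb F\supset K$ be a valued field whose absolute value is trivial on $\C$, and let $w$ be a $\C$-derivation of $\mathbb F$ with $|wf|\leq|f|$ for all $f$. Then at every point of $J_k(\mathbb F)$,
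$$\left|\frac{wx_0-x_1\,wt}{y_0}\right|\leq|\fl|\cdot\max(1,|\phi_1|,\dots,|\phi_\nu|)^{1/e}.$$
\end{itemize}
\end{prop}

\proof Let $M$ be large, and take $k$ from Theorem \ref{schwarz}. At a point of $J_k(\mathbb F)$ define
\begin{align*}
\rho^{-1}&=\max\big\{1,\ |g|,\ |H|^{1/((p+1)n)}\big\},\\
\Lambda&=\max\big\{\rho^{-1},\ |A|,\ |B|,\ |\Delta|^{-1},\ |y_0|^{-1},\ |x_j|^{1/(j+1)},\ |y_j|^{1/(j+1)}\big\}.
\end{align*}
Here $0\leq j\leq k$, and $H$ runs over the $n$-minors of $\sum x_j\tau^j$ and $\sum y_j\tau^j$, for all $n\geq p$ with $Mn+p\leq k$. If $e$ is sufficiently divisible, there are monomials $\phi_i$ in the listed functions with
\begin{equation}\label{phi}
\max(1,|\phi_1|,\dots,|\phi_\nu|)=(\rho^{-3}\Lambda^{3/M})^e.
\end{equation}
Taking $e\geq M(k+1)$, we can add the coordinates of $J_k$ to the $\phi_i$ without affecting \eqref{phi}.

\medskip
We prove (a), using the absolute values $\exp(-\ord_c)$ on $K$. Let $f$ be one of the two coordinates of $P$, and let $\mu\geq0$ be the order of its pole at $c$.

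Suppose that $c\notin S_0$, and take $z=t-t(c)$. Write $f$ as the sum of a function regular at $c$ and a polar part $f_-$. The series $f_-[\tau]$ is a proper rational function of $\tau$ with denominator $(z+\tau)^\mu$, so its Hankel matrix has rank at most $\mu$. Thus the matrix of an $n$-minor of $f[\tau]$ is the sum of a matrix regular at $c$ and a matrix of rank at most $\mu$, whose entries have poles of order at most $\mu+Mn+p$. By Laplace expansion, the minor has a pole of order at most
$$\min(\mu,p+1)(\mu+Mn+p)\leq(M+3)n\mu.$$
If $c\in S_0$, we use the trivial bound $(p+1)(\mu+c_0(Mn+p))$ instead.

Now divide by $(p+1)n$ and sum over $c$. Since $(M+3)/(p+1)\leq3/M$, we get from \eqref{hxy}
$$\sum_c\log\rho_c^{-1}\leq\frac{15(\lambda+1)}{M}\chi+O_{q,M}(1).$$
Next, $f^{(j)}$ has a pole of order at most $(j+1)\mu$ if $c\notin S_0$, and at most $\mu+jc_0$ if $c\in S_0$. Therefore
$$\sum_c\log\Lambda_c\leq\sum_c\log\rho_c^{-1}+22\chi+8(\lambda+1)\chi+O_q(1).$$
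By \eqref{phi}, $h(\Phi(j_kP))/e\leq O_\lambda(\chi/M)+O_{q,M}(1)$. This gives (a), once $M$ is chosen large in terms of $\lambda$ and $\eps$.

\medskip
For (b), we apply Theorem \ref{schwarz} with $u=wt$, $a=A[\tau]$ and $b=B[\tau]$. Since $wf=uf'$ for $f\in K$, the derivation $\delta$ kills $a$ and $b$. In view of \eqref{phi} and the definitions of $\rho$ and $\Lambda$, it is enough to check condition (1) and the inequalities $|u|\leq\rho^{-1}$ and $\gamma^{-1}\leq|\fl|\rho^{-1}$. There are three cases.
\begin{itemize}
\item The absolute value is trivial on $K$. Then $|u|\leq1$, and $\gamma=1$ is attained at $a_0$ or $b_0$.
\item It lies over $c\notin S_0$. With $z=t-t(c)$ we have $|u|=|wz|\leq1$. If $A\neq0$ and $\alpha=\ord_cA$, then $|a|_\rho=\max(|z|,\rho)^\alpha$, attained at $a_0$ or $a_\alpha$. The same holds for $B$. By minimality, $\ord_cA\leq3$ or $\ord_cB\leq5$. So (1) holds and $\rho\leq\gamma\leq1$.
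\item It lies over $c\in S_0$. Then $\rho\leq|z|^{c_0}$ and $|u|\leq|z\,dt/dz|\leq\rho^{-1}$. We also have $|a_j|\rho^j\leq|A|$ and $|b_j|\rho^j\leq|B|$. So $\gamma=\max(|A|^{1/4},|B|^{1/6})\leq\Lambda$ is attained at $a_0$ or $b_0$. By the definition of $\ell_c$, we have $\gamma^{-1}\leq|z|^{\ell_c-1}\leq|\fl|\rho^{-1}$. \qed
\end{itemize}

\section{Solutions of small height}\label{sec4}

In this section we prove Theorems \ref{few} and \ref{small}. We keep the notation of Section \ref{setup}, and write $\pi$ for any projection to $C$.

\subsection{Logarithmic forms and general points}

Let $\theta$ be a rational $1$-form on a smooth surface and let $\Gamma$ be a prime divisor. Put $\ord^{\log}_\Gamma\theta=\min_w\ord_\Gamma\theta(w)$, where $w$ runs over the rational vector fields which are regular and tangent to $\Gamma$ at its generic point. This is the order of $\theta$ as a section of $\Omega^1(\log\Gamma)$. These vector fields satisfy $\ord_\Gamma wf\geq\ord_\Gamma f$ for every rational function $f$.

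\begin{lemma}[Bogomolov]\label{bog}
Let $Y$ be a smooth complex projective surface, $\mathcal D$ a simple normal crossing divisor, and $\theta\neq0$ a rational $1$-form which is regular outside $\mathcal D$. Let $L$ be a $\Q$-divisor supported on $\mathcal D$, with $\ord_\Gamma L\leq\ord^{\log}_\Gamma\theta$ for every component $\Gamma$ of $\mathcal D$. Then $L$ is not big.
\end{lemma}

\proof If $L$ is big, there are $f_0,f_1,f_2\in H^0(Y,nL)$ with $f_1/f_0$ and $f_2/f_0$ algebraically independent. Each $f_i\theta^n$ is a global section of $S^n\Omega^1_Y(\log\mathcal D)$. Take a smooth projective generically finite cover on which the $f_i$ have $n$-th roots and the preimage of $\mathcal D$ has simple normal crossings. The forms $f_i^{1/n}\theta$ are global logarithmic forms there, so they are closed \cite[3.2.14]{De}. Hence $d(f_i/f_0)\wedge\theta=0$ for $i=1,2$, which contradicts the independence. \qed

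\begin{lemma}\label{general}
Let $Z\subset\A^\nu$ be an irreducible variety of dimension $r\geq1$ and degree $D$, over an algebraically closed field of characteristic zero. Let $u\geq2D$ be an integer, $m=3ru$ and $N=Du^r$. For general points $P_1,\dots,P_N$ of $Z$, the polynomials of degree at most $m$ map onto $\bigoplus_i\cO_{Z,P_i}/\mathfrak m_{P_i}^2$.
\end{lemma}

\proof The condition is open on tuples of distinct smooth points, so one example is enough. Take a finite linear projection $Z\to\A^r$ of degree $D$, and a product grid of $u^r$ points over which it is \'etale. Let the $P_i$ be the preimages of the grid. The square of a Lagrange polynomial has degree $2r(u-1)$. It is nonzero at one chosen grid point and vanishes doubly at the others. Polynomials of degree at most $2D-1$ realize all first-order jets at the $D$ points above the chosen one. Since $2r(u-1)+2D-1\leq m$, the lemma follows. \qed

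\subsection{A surface through many sections}

\begin{prop}\label{surface}
Let $Z\subset\A^\nu_K$ be a geometrically integral variety of dimension $r\geq1$ and degree $D$. Let $m\geq2$ be an integer and $h\geq2q+|S_0|+1$. Let $P_1,\dots,P_N\in Z(K)$ be distinct smooth points of height at most $h$. Assume:
\begin{itemize}
\item[(i)] the ideal of $Z$ is generated by polynomials of degree at most $m_1$, the family of all their coefficients has height at most $c_1h$, and $\nu(m_1+c_1)\leq m$;
\item[(ii)] the polynomials of degree at most $m$ map onto $\bigoplus_i\cO_{Z,P_i}/\mathfrak m_{P_i}^2$.
\end{itemize}
Then, after renumbering, there is a geometrically integral curve $T\subset Z$, of some degree $d$, which contains $P_1,\dots,P_{N'}$ as smooth points, where
$$N'\geq\frac{dN}{2Dm^{r-1}}.$$
Moreover, the closure of $T$ in $\P^\nu\times C$ has a resolution $Y$ on which these points define disjoint sections with
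$$P_i^2\geq-8rmh.$$
These sections, the fibres over $S_0$ and the support of the pullback $H$ of the hyperplane at infinity all lie in one simple normal crossing divisor of $Y$.
\end{prop}

\proof {\it Step 1: equations of small height.} Let $\mathfrak n$ be an effective divisor on $C$ of degree $n=\lceil2mh\rceil+2q\leq3mh$. The space $H^0(C,\mathfrak n)$ has dimension $n'=n+1-q\geq2mh$. Let $\mu$ be the number of monomials of degree at most $m$ in $\nu$ variables. Let $W$ be the complex vector space of polynomials of degree at most $m$, with coefficients in $H^0(C,\mathfrak n)$, which vanish at all the $P_i$. Vanishing at one point imposes at most $n'+mh$ linear conditions. So
$$\dim_\C W\geq\mu n'-N(n'+mh)\geq(\mu-\tfrac32N)n'.$$
An element of the $K$-span $KW$ is determined by a suitable set of $\dim_KKW$ of its coefficients. Hence $\dim_KKW\geq\mu-\frac32N$.

By (ii), the polynomials over $K$ of degree at most $m$ which vanish at all the $P_i$ form a space of dimension $\mu-N$, and it maps onto the direct sum of the cotangent spaces $T^*_{P_i}Z$. The subspace $KW$ has codimension at most $N/2$ in it. So $KW$ maps onto $T^*_{P_i}Z$ for at least $N/2$ indices $i$. Call these points {\it good}.

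Let $G_1,\dots,G_{\nu-r}$ be general $\C$-linear combinations of the generators in (i), and let $G_{\nu-r+1},\dots,G_\nu$ be general elements of $W$. Then $G_1,\dots,G_\nu$ are local coordinates on $\A^\nu_K$ at every good point. Each good point is therefore a smooth point of a unique component of $Z\cap\{G_{\nu-r+1}=\dots=G_{\nu-1}=0\}$, and this component is a geometrically integral curve. By B\'ezout's theorem, the degrees of these curves add up to at most $Dm^{r-1}$. So one of them, say $T$ of degree $d$, contains $N'\geq dN/(2Dm^{r-1})$ good points. From now on $P_i$ denotes one of these.

\medskip
{\it Step 2: adjunction.} Homogenizing $G_\alpha$ and clearing the poles of its coefficients gives an effective divisor $\cG_\alpha$ on $Y_0=\P^\nu\times C$. By construction,
$$\sum_{\alpha\leq\nu-r}\cG_\alpha\cdot P_i\leq mh,\qquad \cG_\alpha\cdot P_i\leq4mh\quad\text{for }\alpha>\nu-r.$$
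For $1\leq\alpha\leq\nu-1$, let $Y_\alpha$ be the normalization of the component of $\cG_1\cap\dots\cap\cG_\alpha$ containing $T$. We use adjunction in the following form \cite[Section 4.1]{Ko}. Let $V$ be a normal variety, $V'$ a prime divisor, and $\Theta$ an effective $\Q$-divisor not containing $V'$, with $K_V+V'+\Theta$ being $\Q$-Cartier. Then the restriction of this divisor to the normalization of $V'$ is the canonical class plus an effective $\Q$-divisor. The latter is zero wherever $V$ and $V'$ are smooth and $\Theta$ is zero. By induction,
$$K_{Y_\alpha}+\Theta_\alpha\sim_\Q(K_{Y_0}+\cG_1+\dots+\cG_\alpha)|_{Y_\alpha},$$
where $\Theta_\alpha$ is effective and contains no $P_i$.

Let $Y'$ be the minimal resolution of the surface $Y_{\nu-1}$. Its canonical class is relatively nef, so the same statement holds on $Y'$ by the negativity lemma. Since $K_{Y_0}\cdot P_i\leq2q-2$, we get on $Y'$
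$$P_i^2=2q-2-K_{Y'}\cdot P_i\geq-(4r-3)mh.$$
The pullback of $\cG_\nu$ is effective and contains each $P_j$ with multiplicity one. Hence
$$\sum_{j\neq i}P_j\cdot P_i\leq4mh-P_i^2\leq(4r+1)mh.$$
We also have $(H+\pi^*S_0)\cdot P_i\leq h+|S_0|\leq mh$.

\medskip
{\it Step 3: separating the sections.} As long as some $P_i$ meets another $P_j$, or the strict transform of the support of $H+\pi^*S_0$, blow up a point of intersection. Each centre lying on $P_i$ lowers $P_i^2$ by one, and lowers the intersection number of $P_i$ with these curves by at least one. So at most $(4r+2)mh$ centres lie on $P_i$, and at the end $P_i^2\geq-8rmh$.

Near $P_i$, the total transform of $H+\pi^*S_0+\sum P_j$ now consists of $P_i$ and components of fibres. A section meets each fibre transversally at one smooth point, so the crossings along $P_i$ are normal. We finish with blow-ups away from the sections. \qed

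\subsection{The uniform bound}\

\medskip
{\bf Proof of Theorem \ref{few}.} We may assume that $k_0\geq1$. Suppose that the theorem fails. Then there is a sequence of curves $E_n/K_n$ and equations $R_n$, with the same $q,\lambda,k_0,d_0$, such that the sets $\Sigma_n\subset\Sigma_\lambda(E_n)$ of solutions with $2P\neq O$ satisfy $|\Sigma_n|\to\infty$. By Lemma \ref{bounded}, $\chi_n\to\infty$. Make the choices of Section \ref{setup} for each $n$. Fix a rational $\eps>0$ with
\begin{equation}\label{eps}
128\,k_0(3k_0)^{k_0}\eps<1.
\end{equation}
Take $k,e,\nu,\Phi$ from Proposition \ref{embed}, and put $h_n=\eps e\chi_n$. We identify a point $P$ with $\Phi(j_kP)$.

\medskip
{\it Step 1: choosing general solutions.} Take the ultraproduct of these data along a nonprincipal ultrafilter. We get a differential field $K^*$, a nonzero polynomial $R^*$ over it, and an infinite set $\Sigma^*\subset\A^\nu(K^*)$ of jets of solutions.

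The Zariski closure of $\Sigma^*$ has dimension at most $k_0$. Indeed, consider the partial derivative of $R^*$ with respect to the highest derivative occurring in it. Where it is nonzero, all further derivatives of $x$ are given by fixed rational functions on the hypersurface $R^*=0$. Where it vanishes, we have an equation of smaller degree and use induction. Finally, the jet of $x$ determines that of $y$ up to sign.

Let $Z$ be a geometric component of the closure, of dimension $r\geq1$ and degree $D$. Then $r\leq k_0$, and $\Sigma^*\cap Z$ is dense in $Z$, so $Z$ is defined over $K^*$. Choose $m_1$ such that the ideal of $Z$ is generated in degrees at most $m_1$. This part of the ideal is cut out by vanishing at finitely many points of $\Sigma^*$. By Cramer's rule, it has a basis whose coefficients are polynomials over $\mathbb Z$ in the coordinates of these points. By Proposition \ref{embed}(a), there is a constant $c_1$ such that these coefficients have height at most $c_1h_n$ for almost all $n$.

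Choose an integer $u\geq2D$ so large that $m=3ru$ satisfies
$$m\geq\nu(m_1+c_1),\qquad m\geq6(3r)^r,\qquad m\eps e\geq1.$$
Let $N=Du^r$. By density and Lemma \ref{general}, we can choose distinct smooth points $P_1,\dots,P_N\in\Sigma^*\cap Z$ satisfying condition (ii) of Proposition \ref{surface}.

The following are constructible conditions on finitely many elements of $K^*$: that our equations define a geometrically integral variety of dimension $r$ and degree $D$; that it lies in $\Phi(J_k)$; that the $P_i$ are distinct smooth points of it; and (ii). So they hold for almost all $n$. Fix such an $n$, with $\chi_n$ large enough for Proposition \ref{embed}(a) and for $h_n\geq2q+|S_0|+1$, and drop it from the notation.

\medskip
{\it Step 2: the surface and the form.} Proposition \ref{surface} gives a curve $T\subset\Phi(J_k)$ of degree $d$, and a surface $Y$ with disjoint sections $P_1,\dots,P_{N'}$, such that
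\begin{equation}\label{data}
N'\geq\frac{dm}{2(3r)^r}\geq3,\qquad P_i^2\geq-8rm\eps e\chi,\qquad H\cdot P_i\leq\eps e\chi.
\end{equation}
Consider the rational $1$-form
$$\theta=\frac{dx_0-x_1\,dt}{y_0}$$
on $Y$. Since $N'\geq3$, the function $x_0$ is not constant on $T$, so $\theta\neq0$. The form is regular outside $H$ and the fibres over $S_0$. Put
$$L_0=\pi^*\fl-\frac1eH.$$
Apply Proposition \ref{embed}(b) to the field $\C(Y)$, the generic point of $T$, and the absolute value attached to a prime divisor $\Gamma$. It gives
$$\ord^{\log}_\Gamma\theta\geq\ord_\Gamma L_0.$$
On the section $P_i$ we have $x_1=dx_0/dt$, so $\theta$ pulls back to zero there. Thus $\ord^{\log}_{P_i}\theta\geq1$, while $\ord_{P_i}L_0=0$. By Lemma \ref{bog}, the $\Q$-divisor
$$L=L_0+\sigma\sum_{i=1}^{N'}P_i,\qquad\text{where }\sigma=\frac1{16rm\eps e}\leq1,$$
is not big.

\medskip
{\it Step 3: intersection numbers.} Let $F$ be a fibre of $Y$. The divisor $H$ is nef and $H\cdot F=d$, so $L_0^2\geq-2\chi d/e$. By \eqref{data}, $L_0\cdot P_i\geq\chi/2$ and $\sigma P_i^2\geq-\chi/2$. By \eqref{data} and \eqref{eps},
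$$N'\sigma\geq\frac{d}{32r(3r)^r\eps e}>\frac{4d}{e}.$$
Therefore
$$L^2\geq-\frac{2\chi d}{e}+\frac{N'\sigma\chi}{2}>0,\qquad L\cdot F=N'\sigma-\frac de>0.$$
Since $F$ is nef, Riemann--Roch shows that $L$ is big. This contradicts Step 2. \qed

\medskip
{\bf Proof of Theorem \ref{small}.} When $\chi$ is large in terms of $q$ and $\lambda$, combine Theorems \ref{ode} and \ref{few}; at most four points satisfy $2P=O$. For the remaining values of $\chi$, use Lemma \ref{bounded}. \qed

\section{Integral points}\label{sec5}

In this section we recall why integral points have small height, and deduce Theorem \ref{integral} and Corollary \ref{poly}.

\begin{lemma}\label{siegel}
If $P$ is $S$-integral and $2P\neq O$, then
$$P\cdot O\leq2(2q-2+|S|+12\chi).$$
\end{lemma}

\proof Put $n=2q-2+|S|+12\chi>0$. Let $S'$ be the union of $S$ and the places of bad reduction, so that $2q-2+|S'|\leq n$. Write $P=(x,y)$ with $y^2=(x-e_1)(x-e_2)(x-e_3)$, and let $\xi_i=\sqrt{x-e_i}$. Let $K'$ be the extension of $K$ generated by the $e_i$ and $\xi_i$. We divide heights on $K'$ by $[K':K]$.

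In a minimal model at a place outside $S'$, the $x-e_i$ are integral and the $e_i-e_j$ are units. So the $x-e_i$ have even order and $K'/K$ is unramified there. The $\xi_i\pm\xi_j$ are then units, since their product is $e_j-e_i$. Their ratios do not depend on the model.

By Mason's theorem \cite{Ma}, if $f\in K'$ and both $f$ and $1-f$ are units outside $S'$, then $h(f)\leq n$. Applied to the identities
$$\xi_1\pm\xi_2=(\xi_1-\xi_3)+(\xi_3\pm\xi_2),$$
this shows that both ratios $(\xi_1\pm\xi_2)/(\xi_1-\xi_3)$ have height at most $n$. Heights are invariant under M\"obius transformations over $\C$. So $h(\xi_1/\xi_2)\leq2n$, and both $(x-e_1)/(x-e_2)$ and $(x-e_1)/(e_2-e_1)$ have height at most $4n$.

The last function is independent of the model. In a minimal model at any place $c$, the $e_i$ are integral and $x$ has a pole of order twice the local intersection number of $P$ and $O$. So $(x-e_1)/(e_2-e_1)$ has a pole of at least this order. Hence $2P\cdot O\leq4n$. \qed

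\medskip
{\bf Proof of Theorem \ref{integral}.} Since $\chi\geq1$, Lemma \ref{siegel} shows that all but at most three $S$-integral points lie in $\Sigma_\lambda(E)$, with $\lambda=24+4q+2s$. Now apply Theorem \ref{small}. \qed

\medskip
{\bf Proof of Corollary \ref{poly}.} The equation is minimal at all finite places, so its polynomial solutions are $\{\infty\}$-integral. The height $\chi$ is the least integer with $\deg A\leq4\chi$ and $\deg B\leq6\chi$, and it is positive. So we can take $N=N(0,1)$. \qed

\medskip
{\bf Example.} Let $f\in\C[t]$ be nonconstant and cube-free. If $u^3+v^3=f$ with $u,v\in\C[t]$, then $(-uv,(u^3-v^3)/2)$ is a solution of the minimal equation $y^2=x^3+f^2/4$. This map is at most three-to-one. So $f$ is a sum of two cubes of polynomials in at most $3N(0,1)$ ways, whatever its degree.

\medskip
{\bf Remark.} Both hypotheses of Corollary \ref{poly} are needed. A constant equation has infinitely many constant solutions. On a curve of positive rank, rescaling the equation clears the denominators of any finite set of points, so non-minimal equations can have arbitrarily many polynomial solutions.

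\end{document}
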